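\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}

\title{On the Hopkins--Mahowald conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\rk}{rk}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
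\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\hwedge}{\mathbin{\widehat{\wedge}}}
\newcommand{\longto}{\longrightarrow}
\renewcommand{\:}{\colon}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that the Hopkins--Mahowald conjecture on the $C_p$-Tate spectrum
of an $E(n)$-localized finite complex fails at every prime~$p$ and every
height $n\ge2$. For odd~$p$ we find an additional summand, by combining
Gross--Hopkins duality with a residue pairing. For $p=2$ the obstruction
comes from the monodromy of a formal group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $p$ be a prime, let $V$ be the reduced regular complex representation
of~$C_p$, and let $P_{-k}$ be the Thom spectrum of $-kV$ over $BC_p$.
For a spectrum~$X$, Mahowald's inverse limit
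$$
tX = \holim_k \, (\Sigma P_{-k} \wedge X)
$$
is the Tate construction $X^{tC_p}$ for the trivial action, see
Greenlees--May~\cite[\S16]{GM95}. By the theorems of Lin~\cite{Lin80} and
Gunawardena~\cite{Gun81}, the map $X \to tX$ is a $p$-completion when $X$
is finite. Calculations with the resulting root invariant, as in
Mahowald--Ravenel~\cite{MR93}, suggest that this equivalence matches
chromatic height $n-1$ in the source with height~$n$ in the target.

Let $L_n$ denote $E(n)$-localization. Following work of
Mahowald--Shick~\cite{MS88} and Greenlees--Sadofsky~\cite{GS96}, it was
proved by Hovey--Sadofsky~\cite{HS96} that $t(L_n X)$ is $E(n-1)$-local.
Hopkins and Mahowald conjectured that there is an equivalence
\begin{equation} \label{eq:HM}
t(L_n X) \simeq L_{n-1} X^\wedge_p \vee \Sigma^{-1} L_{n-1} X^\wedge_p
\end{equation}
for finite spectra~$X$ of type $n-1$, and proved this for $n=1$. We take
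the statement from Ando--Morava--Sadofsky~\cite[(1.3)]{AMS98}, where it is
recorded for the group~$C_p$ and all primes~$p$.

Huang~\cite{Hua26} recently showed that $(L_n X)^{t\Sigma_p} \simeq
L_{n-1} L_{K(n)} X$ for $X$ of type $n-1$. Together with the calculations
of Beaudry--Goerss--Henn~\cite{BGH22}, this refutes~\eqref{eq:HM} for
$n=p=2$. In this paper we decide all cases with $n\ge2$.

\begin{theorem} \label{thm:main}
Let $p$ be any prime, let $n\ge2$, and let $X$ be a finite $p$-local
spectrum of type at most $n-1$. Then
$$
\dim K(n-1)_*(t(L_n X)) \ge 3 \cdot \dim K(n-1)_*(X) \,,
$$
with dimensions taken over $K(n-1)_*$. In particular, there is no
equivalence~\eqref{eq:HM}.
\end{theorem}

Thus the Hopkins--Mahowald conjecture holds if and only if $n=1$.

For odd~$p$ we can say where the additional homology lies. The group
$\Delta = \Aut(C_p) = \bF_p^\times$ acts on $tX$, and $p$-locally the
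invariant summand is $X^{t\Sigma_p}$. Gunawardena's theorem implies that
the complementary summand is contractible when $X$ is finite. This ceases
to be true after localization.

\begin{theorem} \label{thm:odd}
Let $p$ be odd, and let $n$ and $X$ be as in Theorem~\ref{thm:main}.
Then $K(n-1)_*(t(L_n X))$ has a nonzero summand on which $\Delta$ acts
through a faithful character. Hence $(L_n X)^{t\Sigma_p} \to
(L_n X)^{tC_p}$ is not a $K(n-1)$-equivalence.
\end{theorem}

One may also consider the variant of~\eqref{eq:HM} with $\Sigma_p$ in
place of~$C_p$, as in~\cite{HS96}. By Huang's theorem this is a form of
the chromatic splitting conjecture in coheight one, and we prove nothing
new about it for odd~$p$. That variant is true for $n=2$ and $p$ odd,
by Shimomura--Yabe~\cite{SY95}, Behrens~\cite{Beh12} and
Goerss--Henn--Mahowald~\cite{GHM14}. The summand in Theorem~\ref{thm:odd}
is therefore present even when chromatic splitting holds.

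Our algebraic setting is that of Ando--Morava--Sadofsky~\cite{AMS98} and
Torii~\cite{Tor03}, \cite{Tor11}. In the same setting,
Barthel--Mann--Ray--Schlank--Senger--Weinstein--Zhou~\cite{BMR26} use
perfectoid geometry to compute the cohomology of a completion of Torii's
field. They find an extra class, which they describe as a potential
obstruction to chromatic splitting when $p-1$ divides $n-1$. Our
arguments apply before that completion, and do not use their calculation.

In Section~\ref{sec:Tate} we reduce the problem to the $K(n)$-local
sphere, and introduce a homology functor~$h_*$ that measures the size of
Tate spectra. In Section~\ref{sec:isom} we identify its value on the
Lubin--Tate spectrum with a ring of isomorphisms of formal groups. We
control the invariants of this ring by a theorem of Gross~\cite{Gro79},
and exhibit a root of unity on which both $\Delta$ and the Morava
stabilizer group act nontrivially. In Section~\ref{sec:det} we deduce
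that the two classes predicted by~\eqref{eq:HM} are nonzero for odd~$p$,
and that twisting by the determinant shifts the $\Delta$-eigenspaces.

In Section~\ref{sec:residue} we pair the Tate spectrum of the
Gross--Hopkins dual~$I_n$ with that of the sphere. This is a topological
counterpart of the self-duality of the localized cohomology of $BC_p$,
cf.~Adams--Gunawardena--Miller~\cite{AGM85}. It produces classes of
arbitrarily high order, which lets us ignore the exotic part of~$I_n$.
Section~\ref{sec:two} treats the prime~$2$. Theorems~\ref{thm:main}
and~\ref{thm:odd} are proved in Section~\ref{sec:proofs}.

\section{The Tate construction and its homology}
\label{sec:Tate}

All spectra are $p$-local. We fix $n\ge2$ and set $m=n-1$.

The representation~$V$ extends to $C_p \rtimes \Delta$, and $C_p$ acts
freely on its unit sphere. Hence there are natural $\Delta$-equivariant
equivalences
\begin{equation} \label{eq:colim}
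tX \simeq \hocolim_k \, (S^{kV} \wedge X)^{hC_p}
	\simeq \hocolim_k F(P_{-k}, X)
\end{equation}
and norm cofiber sequences
\begin{equation} \label{eq:norm}
(S^{-kV} \wedge X)^{hC_p} \longto tX
	\overset{\partial_k}\longto \Sigma P_{-k} \wedge X \,,
\end{equation}
compatibly for varying $k\ge0$. The functor $t$ is exact and lax symmetric
monoidal, see~\cite{GM95} and~\cite[\S I.3]{NS18}. We will repeatedly use
the following result.

\begin{theorem}[\cite{HS96}] \label{thm:HS}
If $X$ is $E(r)$-local, with $r\ge1$, then $tX$ is $E(r-1)$-local.
\end{theorem}

\begin{notation}
Let $\hS = L_{K(n)} S$, and let $\hwedge$ be the $K(n)$-local smash
product. Let $\Gamma_r$ be the Honda formal group law of height~$r$
over~$\bF_p$, with $p$-series $x^{p^r}$.

Let $E$ be the Lubin--Tate $E_\infty$ ring spectrum of $\Gamma_n$ over
$\bF = \bF_{p^n}$, so that $E_0 = W(\bF)[[u_1, \dots, u_m]]$. It has an
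action of $\bG = \bS_n \rtimes \Gal(\bF/\bF_p)$, where $\bS_n$ is the
group of units in $\sO = \End_{\bF}(\Gamma_n)$. Let $\det \: \bG \to
\bZ_p^\times$ be the reduced norm on $\bS_n$, extended trivially over the
Galois group. Let $H \subset \bS_n$ be the kernel of the reduced norm, and
let $U \subset \bS_n$ be the pro-$p$ group of strict automorphisms.
Then $\det(U) = 1 + p\bZ_p$.

Let $E'$ be the Lubin--Tate spectrum of $\Gamma_m$ over~$\bF_p$, let
$\fm \subset E'_0$ be the maximal ideal, and let $K$ be the $E'$-module
$E'/\fm$. This is a $2$-periodic form of $K(m)$. We write
$$
\rk X = \dim_{K(m)_*} K(m)_*(X)
	= \dim_{\bF_p} \bigl( K_0(X) \oplus K_{-1}(X) \bigr) \,,
$$
which may be infinite.
\end{notation}

\begin{lemma} \label{lem:reduction}
For each finite spectrum~$X$ there is a $\Delta$-equivariant isomorphism
$$
K(m)_*(t(L_n X)) \cong K(m)_*(t\hS) \otimes_{K(m)_*} K(m)_*(X) \,.
$$
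\end{lemma}

\begin{proof}
We have $t(L_n X) \simeq t(L_n S) \wedge X$ by exactness. The fiber of
$L_n S \to \hS$ is $E(m)$-local, so its Tate construction is
$K(m)$-acyclic by Theorem~\ref{thm:HS}. Now use the K\"unneth isomorphism.
\end{proof}

\begin{definition}
For each $K(n)$-local spectrum~$X$ let
$$
\Phi(X) = L_{K(m)}(E' \wedge tX)
\qquad\text{and}\qquad
h_*(X) = K_*(tX) = \pi_*(K \wedge_{E'} \Phi(X)) \,.
$$
For $i \in \bZ$ let $h_*(X)^{(i)} \subset h_*(X)$ be the summand where each
$a \in \Delta$ acts by~$a^i$.
\end{definition}

The functor $\Phi$ is exact and lax symmetric monoidal. If $h_*(X)$ is
concentrated in even degrees, then $\pi_0 \Phi(X)$ is $\fm$-adically
complete and
\begin{equation} \label{eq:even}
\pi_0 \Phi(X) / \fm \cong h_0(X) \,,
\end{equation}
by~\cite[Prop.~8.4]{HSt99}.

The Hopkins--Ravenel theorem, in the form given by
Mathew~\cite[Prop.~10.10, Prop.~3.20]{Mat16}, says that $\hS \to E$ is
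descendable. Thus $\hS$ lies in the thick subcategory generated by the
$K(n)$-local $E$-modules, and the $\Tot$-tower of
$E^{\hwedge \bullet+1}$ is pro-constant with value~$\hS$. It follows that
\begin{equation} \label{eq:descent}
\Phi(X) \simeq \Tot \Phi(E^{\hwedge \bullet+1} \hwedge X)
\end{equation}
for each $K(n)$-local~$X$. Descendability also implies that the
$K(n)$-local $E$-based Adams spectral sequence has a horizontal vanishing
line at a finite page.

We write $C(\Omega, N)$ for the continuous functions from a profinite
set~$\Omega$ to~$N$.

\begin{lemma} \label{lem:functions}
Let $M$ be a $K(n)$-local $E$-module with $\pi_* M \cong C(\Omega, E_*)$.
Then $h_*(M) \cong C(\Omega, E_0) \otimes_{E_0} h_*(E)$, and evaluation
embeds this module in $\prod_\Omega h_*(E)$.
\end{lemma}

\begin{proof}
Each $E \hwedge P_{-k}$ is a finitely generated free $E$-module,
so~\eqref{eq:colim} gives $tM \simeq M \wedge_E tE$. The functor
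$C(\Omega, -)$ is exact on finitely generated $E_0$-modules, and agrees
there with $C(\Omega, E_0) \otimes_{E_0} -$. Hence $C(\Omega, E_0)$ is
flat, which gives the isomorphism. Evaluation is injective on
$C(\Omega, N)$ for each finitely generated submodule~$N$ of $h_q(E)$,
hence also on their union.
\end{proof}

\section{A ring of isomorphisms}
\label{sec:isom}

Let $\fp = (p, u_1, \dots, u_{m-1})$ and $u = u_m$, so that $E_0/\fp =
\bF[[u]]$. Let $\Gamma$ be the reduction modulo~$\fp$ of the universal
deformation of~$\Gamma_n$. We choose the $u_i$ and the coordinate $x \in
E^0(\bC P^\infty)$ to be Galois invariant, and such that $[p]_\Gamma(x)$
has leading term $u x^{p^m}$. Since $[p]_\Gamma(x) \equiv x^{p^n} \bmod u$,
we can write
\begin{equation} \label{eq:pseries}
[p]_\Gamma(x) = x^{p^m} (u \varepsilon + x^{p^n - p^m})
\qquad\text{with}\qquad \varepsilon \in 1 + x \bF_p[[u,x]] \,.
\end{equation}

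The spectrum $tE$ is even periodic, and
$$
T = \pi_0(tE) = \bigl( E_0[[x]]/[p](x) \bigr) [1/x]
$$
is flat over~$E_0$. By~\eqref{eq:pseries} we have $T/\fp T = \bF((x))$,
with $u\varepsilon = -x^{p^n-p^m}$ in this field. The $p$-series is a
power series in $x^{p^m}$, so Weierstrass preparation shows that $x^{p^m}$
has degree at most $p-1$ over $\bF((u))$. Hence $\bF((x))$ is a finite
extension of $\bF((u))$ of separable degree at most $p-1$.

\begin{definition}
Let $L$ be the $\bF((u))$-algebra that classifies isomorphisms $\Gamma \to
\Gamma_m$, let $b \in L^\times$ be the linear coefficient of the universal
isomorphism, and let
$$
B = L \otimes_{\bF((u))} \bF((x)) \,.
$$
\end{definition}

By Lazard's theorem, $L$ is a union of nonzero finite \'etale
$\bF((u))$-algebras. Comparing the leading terms of the two $p$-series
gives $b^{p^m-1} = u$.

\begin{theorem}[{\cite[Thm.~3.5]{Gro79}, cf.~\cite[\S2.3]{Tor03}}]
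\label{thm:Gross}
The ring $L \otimes_{\bF} \bF'$ is a field, for each finite field $\bF'$
containing $\bF$ and $\bF_{p^m}$.
\end{theorem}

\begin{lemma} \label{lem:hE}
The graded ring $h_*(E)$ is concentrated in even degrees, with $h_0(E)
\cong B$.
\end{lemma}

\begin{proof}
Both $E'$ and $tE$ are even periodic and Landweber exact. Hence $E' \wedge
tE$ is even, and $\pi_0(E' \wedge tE)$ is a flat $E'_0$-algebra that
classifies isomorphisms between their formal groups. Its quotient $h_0(E)$
therefore classifies maps from $T$ to an $\bF_p$-algebra, together with
an isomorphism from the induced formal group law to~$\Gamma_m$. The
existence of such an isomorphism forces $\fp$ to map to zero.
\end{proof}

The group $\bG \times \Delta$ acts on $B$, and preserves the subfield
$\bF((x))$ with its valuation. Explicitly, $g \in \bS_n$ acts
$\bF$-linearly, and sends $x$ to a power series $\theta_g(x) = \lambda_g x
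+ \dots$. This series is an isomorphism from $\Gamma$ to its transform
under~$g$. It reduces modulo~$u$ to $g$ or to $g^{-1}$, according to one's
conventions. Since $g$ fixes the coordinate of~$E'$, we have $g(b) =
\lambda_g^{-1} b$. The Galois group fixes $u$, $x$ and~$b$. An element
$a \in \Delta$ fixes~$L$, and sends $x$ to $[a^{\pm1}]_\Gamma(x)$. None of
these signs will matter.

\begin{proposition} \label{prop:invariants}
Each element of $B$ that is fixed by~$H$ is also fixed by~$U$.
\end{proposition}

\begin{proof}
We first show that $\bF((x))^H = \bF$. Otherwise $H$ fixes a nonzero
element~$z$ of positive valuation. It then fixes $\bF((z))$, over which
$\bF((x))$ is finite, so a subgroup $H_1 \subset H$ of finite index acts
trivially on $\bF[[u]]$. For $g \in H_1$ the series $\theta_g$ is an
automorphism of~$\Gamma$. Hence $H_1$ lies in the image of the
$\bZ_p$-linear reduction map
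$$
\End_{\bF[[u]]}(\Gamma) \longto \sO \,.
$$
The source has rank at most~$m^2$, because $\Gamma$ has height~$m$ over
$\bF((u))$. On the other hand, if $y \in \sO$ has reduced trace zero, then
$\exp(p^r y) \in H_1$ for all large~$r$. The $\bQ_p$-span of $H_1$
therefore contains $y = \lim_r p^{-r} (\exp(p^r y) - 1)$, and has
dimension at least $n^2-1$. This is a contradiction, since $n^2 - 1 > m^2$
for $n\ge2$.

Next, let $B_0 \subset B$ be the subalgebra of elements that are algebraic
over~$\bF$. The minimal polynomial over $\bF((x))$ of an $H$-invariant
element of~$B$ is $H$-invariant. Hence $B^H \subset B_0$.

For $\bF'$ as in Theorem~\ref{thm:Gross}, the ring $B \otimes_{\bF} \bF'$
is reduced, being a union of \'etale $\bF'((x))$-algebras. It is also the
tensor product over $\bF'((u))$ of the field $L \otimes_{\bF} \bF'$ with a
finite extension of separable degree at most $p-1$. It is therefore a
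product of at most $p-1$ fields. Every finite dimensional subalgebra
of~$B_0$ is \'etale, and splits over some such~$\bF'$. Thus $B_0$ is an
\'etale $\bF$-algebra of dimension at most $p-1$, and its automorphism
group embeds in $\Sigma_{p-1}$. Each element of the pro-$p$ group~$U$ is
a $(p-1)!$-th power in~$U$, so $U$ acts trivially on~$B_0$.
\end{proof}

\begin{lemma} \label{lem:root}
Let $p$ be odd. There are an element $s \in B$ with $s^{p-1} = -1$, and
signs $\epsilon, \epsilon' \in \{\pm1\}$, such that
$$
g(s) = \det(g)^{\epsilon} s
\qquad\text{and}\qquad
a(s) = a^{\epsilon'} s
$$
for all $g \in \bG$ and $a \in \Delta$.
\end{lemma}

\begin{proof}
Let $w \in 1 + x\bF_p[[x]]$ be the unique element with $w^{p-1} =
\varepsilon$ in $\bF((x))$, and set
$$
s = b^{(p^m-1)/(p-1)} \, x^{-p^m} w \,.
$$
Then $s^{p-1} = u \varepsilon x^{p^m-p^n} = -1$, and $s$ is Galois
invariant. For $g \in \bS_n$ the ratio $g(s)/s$ is a unit in $\bF[[x]]$
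with constant term
$$
\bar\lambda_g^{-(p^m-1)/(p-1) - p^m} = \bar\lambda_g^{-(p^n-1)/(p-1)} \,,
$$
where $\bar\lambda_g \in \bF^\times$ is the reduction of~$\lambda_g$. The
ratio is a $(p-1)$-th root of unity, so it is equal to its constant term.
This gives the first formula, because the reduced norm of an element of
$\bS_n$ is congruent modulo~$p$ to the norm of its linear coefficient.
Likewise, $a(s)/s$ equals its constant term $a^{\mp p^m} = a^{\mp1}$.
\end{proof}

\section{The determinant extension}
\label{sec:det}

Let $Z = E^{h \ker(\det)}$ be the homotopy fixed point spectrum of
Devinatz--Hopkins~\cite{DH04}. It is a $K(n)$-local $E_\infty$ ring
spectrum, with an action of $\bZ_p^\times$ by maps~$\psi^c$, and with a
ring map $i \: Z \to E$ satisfying $g i = i \psi^{\det(g)}$.
By~\cite[\S2, Prop.~6.3]{DH04} there are isomorphisms
\begin{equation} \label{eq:DH}
\pi_*(E \hwedge Z) \cong C(\bZ_p^\times, E_*)
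\qquad\text{and}\qquad
\pi_*(E \hwedge E \hwedge Z) \cong C(\bG \times \bZ_p^\times, E_*) \,.
\end{equation}
Evaluation at~$z$, or at $(g,z)$, is induced by $1 \wedge i\psi^z$, or by
$1 \wedge g \wedge i\psi^z$, followed by the product in~$E$. Thus the
actions on $E$ and on~$Z$ are given on $f \in C(\bZ_p^\times, E_*)$ by
\begin{equation} \label{eq:actions}
(gf)(z) = g(f(\det(g)^{-1} z))
\qquad\text{and}\qquad
(\psi^c f)(z) = f(cz) \,.
\end{equation}

\begin{lemma} \label{lem:no-solution}
Let $y \in h_0(Z)$ and $c \in 1 + p\bZ_p$. If $\psi^c y - y = r \cdot 1$
with $r \in \bF_p$, then $r = 0$.
\end{lemma}

\begin{proof}
The image $i(y) \in B$ is fixed by~$H$. Choose $g \in U$ with $\det(g) =
c$. Then $r = g(i(y)) - i(y) = 0$ in the nonzero ring~$B$, by
Proposition~\ref{prop:invariants}.
\end{proof}

For the rest of this section $p$ is odd. We use the standard models for
the powers of the determinant sphere, cf.~\cite{BBGS22}.

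\begin{definition}
Fix an integer~$c$ that generates $\bZ_p^\times$ topologically, and write
$\psi = \psi^c$. For $j \in \bZ$ define $S(j)$ by the cofiber sequence
\begin{equation} \label{eq:Sj}
S(j) \longto Z \overset{\psi - c^j}\longto Z
	\overset{\delta}\longto \Sigma S(j) \,.
\end{equation}
\end{definition}

The operator $\psi - 1$ on $C(\bZ_p^\times, E_*)$ is surjective, with
kernel the constant functions, since it computes the continuous cohomology
of a coinduced module. Multiplying by the function $z^j$, we see that
$\psi - c^j$ is surjective with kernel $E_* \{z^j\}$. Hence $S(0) \simeq
\hS$, and
\begin{equation} \label{eq:Morava-Sj}
\pi_*(E \hwedge S(j)) \cong E_* \langle {\det}^{-j} \rangle
\end{equation}
as Morava modules. In particular, $S(j)$ is $K(n)$-locally invertible,
by~\cite[Thm.~1.3]{HMS94}.

\begin{proposition} \label{prop:two-classes}
The groups $h_0(\hS)^{(0)}$ and $h_{-1}(\hS)^{(0)}$ are nonzero.
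\end{proposition}

\begin{proof}
The classes $1 \in h_0(\hS)$ and $\delta(1) \in h_{-1}(\hS)$ are
$\Delta$-invariant, and the first maps to $1 \ne 0$ in~$B$. If $\delta(1)
= 0$, then $\psi y = y + 1$ for some $y \in h_0(Z)$. Applying $\psi$ a
total of $p-1$ times takes $y$ to $y - 1$. This contradicts
Lemma~\ref{lem:no-solution}, since $c^{p-1} \in 1 + p\bZ_p$.
\end{proof}

Let $\omega \: \bZ_p^\times \to \bF_p^\times \to \bZ_p^\times$ be the
Teichm\"uller character.

\begin{lemma} \label{lem:unit}
There is a unit $\tilde s \in \pi_0 \Phi(Z)$ with $\psi(\tilde s) =
\omega(c)^{\epsilon} \tilde s$ and $a(\tilde s) = \omega(a)^{\epsilon'}
\tilde s$ for all $a \in \Delta$.
\end{lemma}

\begin{proof}
Let $d = 2(p-1)$, and write $\mu_d(A)$ for the group of $d$-th roots of
unity in a commutative ring~$A$. Since $d$ is prime to~$p$, the space of
$E_\infty$ ring maps from $S[C_d]$ to a $p$-local $E_\infty$ ring
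spectrum~$R$ is equivalent to the discrete set $\mu_d(\pi_0 R)$.
Hence~\eqref{eq:descent} exhibits $\mu_d(\pi_0 \Phi(Z))$ as the equalizer
of the two coface maps
$$
\mu_d(\pi_0 \Phi(E \hwedge Z)) \rightrightarrows
	\mu_d(\pi_0 \Phi(E \hwedge E \hwedge Z)) \,.
$$
By~\eqref{eq:DH} and Lemmas~\ref{lem:functions} and~\ref{lem:hE}, the
functor $h_*$ takes even values on $E \hwedge Z$ and $E \hwedge E \hwedge
Z$. By~\eqref{eq:even} and Hensel's lemma we may therefore replace
$\pi_0 \Phi$ by $h_0$ in this diagram.

For $g \in \bG$, consider the map $E \hwedge E \hwedge Z \to E \hwedge Z$
that applies $g$ to the second factor and then multiplies the first two.
Its composites with the coface maps are the identity and~$g$. These maps
are jointly injective on~$h_0$, by Lemma~\ref{lem:functions}. Hence
$$
\mu_d(\pi_0 \Phi(Z)) \cong
	\mu_d \bigl( C(\bZ_p^\times, E_0) \otimes_{E_0} B \bigr)^{\bG} \,,
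$$
compatibly with the actions of $\psi$ and~$\Delta$. The element
$\omega^\epsilon \otimes s$ is a $\bG$-invariant $d$-th root of unity,
by~\eqref{eq:actions} and Lemma~\ref{lem:root}. The same formulas show
that the corresponding element~$\tilde s$ transforms as stated.
\end{proof}

\begin{proposition} \label{prop:shift}
If $h_*(S(j))^{(0)} \ne 0$, then $h_*(\hS)^{(i)} \ne 0$ for $i =
-\epsilon \epsilon' j$.
\end{proposition}

\begin{proof}
Multiplication by $\tilde s^{-\epsilon j}$ is an isomorphism
$h_*(Z)^{(0)} \to h_*(Z)^{(i)}$. These are $\bF_p$-vector spaces, so
$$
(\psi - 1)(\tilde s^{-\epsilon j} y)
	= c^{-j} \tilde s^{-\epsilon j} (\psi - c^j)(y) \,.
$$
By the hypothesis and~\eqref{eq:Sj}, the operator $\psi - c^j$ is not
bijective on $h_*(Z)^{(0)}$. Hence $\psi - 1$ is not bijective on
$h_*(Z)^{(i)}$, and the claim follows from~\eqref{eq:Sj} for $j=0$.
\end{proof}

\section{A residue pairing}
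\label{sec:residue}

We continue to assume that $p$ is odd. Let $M_n X$ be the fiber of $L_n X
\to L_m X$. Write $A^\vee = \Hom(A, \bQ/\bZ_{(p)})$, let $I$ be the
Brown--Comenetz spectrum, with $[X, I] = (\pi_0 X)^\vee$, and let $I_n =
F(M_n S, I)$.

\begin{theorem}[{\cite{HG94}, \cite[Thm.~2]{Str00}}] \label{thm:GH}
The spectrum $I_n$ is $K(n)$-local and invertible, with Morava module
$\pi_*(E \hwedge I_n) \cong \Sigma^{n^2-n} E_* \langle \det \rangle$.
\end{theorem}

At small primes the Morava module does not determine~$I_n$. The following
standard observation suffices for our purposes.

\begin{lemma} \label{lem:isogeny}
There are $j \in \{\pm1\}$ and $N\ge0$ such that $p^N \: I_n \to I_n$
factors through $\Sigma^{n^2-n} S(j)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:Morava-Sj} and Theorem~\ref{thm:GH} we can choose $j$ so that
the invertible spectrum $Q = \Sigma^{n^2-n} S(j) \hwedge I_n^{-1}$ has
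Morava module~$E_*$. Consider its Adams spectral sequence
$$
H^r_c(\bG; E_q) \Longrightarrow \pi_{q-r}(Q) \,.
$$
For $q \ne 0$ these groups are annihilated by a power of~$p$, because $E_q
= 0$ for $q$ odd, and the central element $1+p \in \bG$ acts on $E_q$ by
$(1+p)^{\pm q/2}$ for $q$ even. Only finitely many differentials can leave
bidegree $(0,0)$, due to the horizontal vanishing line. Hence some
$p$-power multiple of the generator in that bidegree is realized by a map
$\hS \to Q$. The same argument for $Q^{-1}$ gives a map $Q \to \hS$.

After scaling by a $p$-adic unit, the composite $f \in \pi_0(\hS)$ maps to
a power $p^a$ in~$E_0$. The vanishing line for~$\hS$ shows that $f - p^a$
is nilpotent, so $f$ divides some~$p^N$. Thus $p^N \: \hS \to \hS$ factors
through~$Q$. Now smash with~$I_n$.
\end{proof}

For any spectrum~$W$, the equivalence~\eqref{eq:colim} gives a
$\Delta$-equivariant isomorphism
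\begin{equation} \label{eq:dual}
\pi_1 t(F(W,I)) \cong \colim_k \, \pi_{-1}(P_{-k} \wedge W)^\vee \,.
\end{equation}

\begin{definition}
The \emph{residue pairing}
$$
\langle -, - \rangle \: \pi_1 t(F(W,I)) \otimes \pi_0(tW)
	\longto \bQ/\bZ_{(p)}
$$
is given by $\langle \phi, y \rangle = \phi_k(\partial_k y)$, where
$\phi_k$ represents $\phi$ at the $k$-th stage of~\eqref{eq:dual}. This is
well defined, because the maps $\partial_k$ in~\eqref{eq:norm} are
compatible.
\end{definition}

\begin{proposition} \label{prop:high-order}
For each $N\ge0$ there is a finite spectrum~$Y$ of type~$m$ such that
$p^N$ does not annihilate $\bigl( \pi_1 t(I_n \wedge DY) \bigr)^\Delta$.
\end{proposition}

\begin{proof}
By Hopkins--Smith~\cite[Prop.~5.14]{HSm98} there is a generalized Moore
spectrum~$Y$ with $E_*(Y) = E_*/J$, where
$$
J = (p^{i_0}, u_1^{i_1}, \dots, u_{m-1}^{i_{m-1}})
\qquad\text{and}\qquad i_0 > N \,.
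$$
Let $W = M_n Y$, so that $F(W, I) \simeq I_n \wedge DY$. By
Theorem~\ref{thm:HS} the spectrum $t(L_m Y) \simeq t(L_m S) \wedge Y$ is
contractible, so $tW \simeq t(L_n Y)$. The bottom cell of~$Y$ therefore
defines a $\Delta$-invariant class $\iota \in \pi_0(tW)$. The map $W \to
L_n Y \to E \wedge Y$ sends $\iota$ to
$$
1 \in \pi_0 t(E \wedge Y) = T/JT \,.
$$
The $E_0$-module $p^N (E_0/J)$ contains a copy of $E_0/\fp$. Since $T$ is
flat and $T/\fp T \ne 0$, it follows that $p^N \ne 0$ in $T/JT$.

Let $\Lambda \subset T/JT$ be the image of $\pi_0 (E \wedge Y)^{hC_p} =
E^0(BC_p)/J$. It is a Noetherian local ring, whose maximal ideal contains
the Euler class~$e$ of~$V$. By~\eqref{eq:norm} and the Thom isomorphism,
the kernel of $\partial_k$ on $T/JT$ is $e^k \Lambda$. These kernels have
trivial intersection, by Krull's theorem. Hence $\partial_k(p^N) \ne 0$
for some~$k$, and by naturality
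$$
p^N \partial_k(\iota) \ne 0 \quad\text{in}\quad
	\pi_{-1}(P_{-k} \wedge W) \,.
$$
Choose a character $\phi_k$ that is nonzero on this element. The element
is $\Delta$-invariant and $p-1$ is invertible, so by averaging we may
assume that $\phi_k$ is $\Delta$-invariant. Its class~$\phi$
in~\eqref{eq:dual} then satisfies $\langle p^N \phi, \iota \rangle \ne 0$.
\end{proof}

\begin{proposition} \label{prop:twist}
For some $j \in \{\pm1\}$ we have $h_*(S(j))^{(0)} \ne 0$.
\end{proposition}

\begin{proof}
Take $j$ and $N$ from Lemma~\ref{lem:isogeny}, and then $Y$ from
Proposition~\ref{prop:high-order}. The summand $(tS(j))^{h\Delta}$ is
$E(m)$-local by Theorem~\ref{thm:HS}. If it were $K(m)$-acyclic it would
be $E(m-1)$-local, so its smash product with $DY$ would be contractible.
By Lemma~\ref{lem:isogeny}, multiplication by $p^N$ would then be null on
$(t(I_n \wedge DY))^{h\Delta}$, contrary to the choice of~$Y$.
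\end{proof}

\section{A third class at the prime two}
\label{sec:two}

In this section $p=2$. The elements $5$ and $-1$ of $\bZ_2^\times$ define
an action of $\bZ \times C_2$ on~$Z$. Let $S' = Z^{h\bZ}$, with its residual
$C_2$-action. It is the fiber of $\psi^5 - 1$, so $\Phi(S') \simeq
\Phi(Z)^{h\bZ}$.

\begin{lemma} \label{lem:C2-descent}
The canonical map $\Phi(\hS) \to \Phi(S')^{hC_2}$ is an equivalence.
\end{lemma}

\begin{proof}
The operator $\psi^5 - 1$ on $C(\bZ_2^\times, E_*)$ is surjective, and its
kernel consists of the functions on $\bZ_2^\times/(1+4\bZ_2) \cong C_2$.
Hence the equivariant $E$-algebra map $E \hwedge S' \to F(C_{2+}, E)$
induced by $S' \to Z \to E$ is an equivalence. It follows that
$$
\Phi(X) \longto \Phi(X \hwedge S')^{hC_2}
$$
is an equivalence for each $K(n)$-local $E$-module~$X$. The spectra~$X$
with this property form a thick subcategory, which contains~$\hS$ by
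descendability.
\end{proof}

\begin{definition}
Let $\bZ^2$ act on $\Phi(Z)$ through the surjection $\bZ^2 \to \bZ \times
C_2$, and set $R = \Phi(Z)^{h\bZ^2}$. The unit $E' \to \Phi(Z)$ induces a
map $F(B\bZ^2_+, E') \to R$. Let $\zeta, \alpha \in \pi_{-1}(R)$ be the
images of the classes pulled back from the generator of $\widetilde
E'^1(S^1)$ along the first and second projections $B\bZ^2 \to B\bZ = S^1$,
respectively.
\end{definition}

The first projection factors through $B(\bZ \times C_2)$. By
Lemma~\ref{lem:C2-descent}, $\zeta$ is therefore the image of a class in
$\pi_{-1} \Phi(\hS)$, which we also denote by~$\zeta$.

\begin{lemma} \label{lem:independent}
The images of $\zeta$ and $\alpha$ in $\pi_{-1}(K \wedge_{E'} R)$ are
linearly independent over~$\bF_2$.
\end{lemma}

\begin{proof}
Restriction to the $1$-skeleton of the torus $B\bZ^2$ maps $R$ to the fiber
of
$$
(\psi^5 - 1, \psi^{-1} - 1) \: \Phi(Z) \longto \Phi(Z) \times \Phi(Z) \,.
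$$
It sends $\zeta$ and $\alpha$ to the boundaries of $(1,0)$ and $(0,1)$, up
to sign. If $r_1 \zeta + r_2 \alpha$ vanishes in $\pi_{-1}(K \wedge_{E'}
R)$, then there is a class $y \in h_0(Z)$ with $\psi^5 y - y = r_1$ and
$\psi^{-1} y - y = r_2$. Both $5$ and $-1$ lie in $1 + 2\bZ_2$, so $r_1 =
r_2 = 0$ by Lemma~\ref{lem:no-solution}.
\end{proof}

\begin{proposition} \label{prop:two}
For $p=2$ we have $\rk t\hS \ge 3$.
\end{proposition}

\begin{proof}
The class $1 \in h_0(\hS)$ is nonzero because $B \ne 0$, and $\zeta \in
h_{-1}(\hS)$ is nonzero by Lemma~\ref{lem:independent}. Suppose that $\rk
t\hS \le 2$, so that these classes form a basis. Then
$$
(1, \zeta) \: E' \vee \Sigma^{-1} E' \longto \Phi(\hS)
$$
is a map of $K(m)$-local $E'$-modules that becomes an equivalence after
applying $K \wedge_{E'} -$. It is therefore an equivalence, and $\pi_0
\Phi(\hS) = E'_0$.

Here $V$ is the complex sign representation. Its unit circle $S(V)$ has
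orbit space $B\bZ$, mapping to $BC_2$ by the surjection $\bZ \to C_2$.
For each $E'$-module~$M$ with $C_2$-action, the cofiber sequence $S(V)_+
\to S^0 \to S^V$ and the Thom isomorphism give a natural Gysin sequence
\begin{equation} \label{eq:Gysin}
\Sigma^{-2} M^{hC_2} \overset{e}\longto M^{hC_2} \longto M^{h\bZ}
	\overset{\partial}\longto \Sigma^{-1} M^{hC_2}
\end{equation}
of $E'$-modules, where $e$ is the Euler class. For $M = \Phi(S')$ its
second map is $\Phi(\hS) \to R$.

By naturality for $E' \to \Phi(S')$, the class $\partial\alpha \in \pi_0
\Phi(\hS)$ is the image of an element of $E'^0(BC_2)$ that is annihilated
by $e \ne 0$. That element lies in the maximal ideal of the local ring
$E'^0(BC_2)$. The homomorphism
$$
E'^0(BC_2) \longto \pi_0 \Phi(\hS) = E'_0
$$
is a map of $E'_0$-algebras, hence is surjective and local. Thus
$\partial\alpha \in \fm$, so $\partial\alpha$ maps to zero in $h_0(\hS)$.

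Applying $K \wedge_{E'} -$ to~\eqref{eq:Gysin}, we conclude that the image
of $\alpha$ in $\pi_{-1}(K \wedge_{E'} R)$ comes from $h_{-1}(\hS) =
\bF_2\{\zeta\}$. This contradicts Lemma~\ref{lem:independent}.
\end{proof}

\section{The Hopkins--Mahowald conjecture}
\label{sec:proofs}

We can now collect the results. Recall that $n\ge2$, that $\hS = L_{K(n)}
S$, and that $\rk$ denotes the dimension of $K(n-1)$-homology.

\begin{theorem} \label{thm:sphere}
For each prime~$p$ we have $\rk t\hS \ge 3$. If $p$ is odd, then the
$\Delta$-invariant part of $K(n-1)_*(t\hS)$ has dimension at least~$2$,
and for some $i \in \{\pm1\}$ the summand where $a \in \Delta$ acts by
$a^i$ is nonzero.
\end{theorem}

\begin{proof}
For $p=2$ this is Proposition~\ref{prop:two}. For $p$ odd, the invariant
part has dimension at least~$2$ by Proposition~\ref{prop:two-classes}.
Propositions~\ref{prop:twist} and~\ref{prop:shift} show that
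$h_*(\hS)^{(i)} \ne 0$ for some $i \in \{\pm1\}$. The character $a \mapsto
a^i$ is faithful, hence nontrivial, so the total dimension is at least~$3$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:odd}]
Since $X$ is finite of type at most $n-1$, we have $0 < \rk X < \infty$.
Lemma~\ref{lem:reduction} and Theorem~\ref{thm:sphere} give
$$
\rk t(L_n X) = \rk t\hS \cdot \rk X \ge 3 \rk X \,.
$$
Neither $p$-completion nor $L_{n-1}$ changes $K(n-1)$-homology, so the
right hand side of~\eqref{eq:HM} has rank $2 \rk X$. This proves
Theorem~\ref{thm:main}.

For $p$ odd, $K(n-1)_*((L_n X)^{t\Sigma_p})$ is the $\Delta$-invariant
part of $K(n-1)_*(t(L_n X))$. The isomorphism of
Lemma~\ref{lem:reduction} is $\Delta$-equivariant, so
Theorem~\ref{thm:odd} follows from the last assertion of
Theorem~\ref{thm:sphere}.
\end{proof}

\begin{remark}
The argument gives a lower bound, and does not determine the homotopy type
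of $t(L_n X)$. It also shows why height one is exceptional. In
Proposition~\ref{prop:shift} a twist by the determinant is exchanged for a
character of the finite group~$\Delta$. This is possible because $c$
and~$\omega(c)$ agree in $K(n-1)_*$, which is false for $n=1$.
\end{remark}

\end{document}
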